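\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\zz}{\mathbb Z}
\newcommand{\qq}{\mathbb Q}
\newcommand{\cc}{\mathbb C}
\newcommand{\pp}{\mathbb P}
\newcommand{\aaa}{\mathbb A}
\newcommand{\laz}{\mathbb L}
\newcommand{\co}{\mathcal O}
\newcommand{\ca}{\mathcal A}
\newcommand{\ce}{\mathcal E}
\newcommand{\cf}{\mathcal F}
\newcommand{\cv}{\mathcal V}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\MGL}{\operatorname{MGL}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Th}{\operatorname{Th}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\proj}{\mathbf{Proj}}
\newcommand{\ffi}{\varphi}
\newcommand{\ov}{\overline}
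\newcommand{\wt}{\widetilde}

\begin{document}

\title{Realization of unstable algebras in Algebraic Cobordism}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In characteristic zero, the positive part of the algebraic cobordism ring of a smooth variety is an unstable algebra over the poly-operations classified by A.Vishik. We prove the converse: every unstable algebra which is finitely generated as an abelian group is the cobordism of a smooth affine rational variety over $\qq$, and remains so after any extension of the base field. This gives a purely algebraic characterization of the finitely generated Chow rings of smooth varieties. The main step is a theorem on generic supports. After adding parameters, any class $x$ of positive codimension on a smooth affine variety has a support which carries exactly the ideal generated by the values of operations on $x$.
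\end{abstract}

\tableofcontents

\section{Introduction}

A classical problem of N.Steenrod asks which graded rings are cohomology rings of spaces. Cohomological operations give necessary conditions, but these are not sufficient, as was shown by the solution of the Hopf invariant one problem \cite{Ad}. Passing to complex cobordism strengthens the conditions, yet higher obstructions remain.

The same question can be asked about the Chow ring of a smooth variety, and about its refinement, the algebraic cobordism $\Omega^*$ of M.Levine and F.Morel \cite{LM}. In codimension one there is the theorem of L.Claborn \cite{Cl} that every abelian group is the class group of a Dedekind domain. In higher codimension restrictions appear, starting with the Steenrod operations of V.Voevodsky and P.Brosnan \cite{Vo,Br}. In \cite{Vi}, A.Vishik classified all operations and poly-operations on $\Omega^*$, additive or not, in terms of power series over the Lazard ring $\laz$. The classification led to strong new restrictions: the $\laz$-module $\Omega^*(X)$ has relations in positive codimension \cite{ViL}, and there are similar bounds for all its syzygies, due to P.Sechin \cite{Se}. These results are necessary conditions. They leave open whether the operations account for \emph{all} the structure which cobordism rings have in common.

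We show that, under the natural finiteness assumption, they do. Call a graded group with an action of all poly-operations an \emph{unstable algebra} (Definition \ref{unst}). Theorem \ref{MAIN} says that \emph{every unstable algebra which is finitely generated as an abelian group is isomorphic to $\Omega^{>0}(X)$ for a smooth affine rational variety $X$ over $\qq$}, and the same $X$ works over every field of characteristic zero. No primes are inverted, torsion is allowed, and the isomorphism holds in all positive degrees. So the algebro-geometric Steenrod problem has no higher obstructions. In particular, a graded ring which is finitely generated as a group is the Chow ring of a smooth connected variety in characteristic zero if and only if it comes from an unstable algebra (Theorem \ref{chow}).

The geometric content is in Theorem \ref{supp}. If a class $x\in\Omega^n(X)$ vanishes outside a closed subset $Z$, then so does every operation applied to $x$. Thus any support of $x$ also supports the ideal $I(x)$ generated by these values. We prove that \emph{for affine $X$ a generic support of $x$ supports nothing else}. Consequently, any finite set of relations which is closed under operations can be imposed on $\Omega^*(X)$ by passing to an open subset of $X\times\aaa^M$. The closest earlier result known to us is Vishik's theorem \cite{ViI} that, over flexible fields, numerically trivial cycles modulo $p$ are anisotropic. There, too, extra parameters are used to find a representative with few cycles on it.

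To construct the support, we represent $x$ by a finite morphism $W\to X$, using the theorem of J.Koll\'ar and C.Voisin \cite{KV}, and put this morphism into a large linear family. The cycles on the image of the family then come from Hilbert schemes of points, that is, they are multiple point classes. These classes turn out to be operations with coefficients in $\Omega^*(X)$, and the classification of \cite{Vi} places them in $I(x)$. The idea that multi-singularity classes are cobordism operations is due to M.Kazarian \cite{Kaz}. It was established algebraically by T.Ohmoto \cite{Oh}, who also used Hilbert schemes and Vishik's results. We need a version in which the singularity type is an arbitrary cycle varying over $X$, and we derive it from a theorem of G.Garkusha and A.Neshitov \cite{GN}. Generic supports allow us to realize quotients. Subalgebras are realized by a second construction, a smooth affine model of the motivic space $S/(S-Z)$, which we iterate in the manner of T.Ganea \cite{Ga}.

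The varieties we obtain are affine and of large dimension. We do not treat realization by projective varieties, infinitely generated algebras, or positive characteristic.

Section \ref{s2} introduces unstable algebras. In Section \ref{s3} we construct generic representatives of cobordism classes, and in Section \ref{s4} we show that their multiple point classes are operations. The two main theorems are stated and proved in Section \ref{s5}. Section \ref{s6} contains applications.

\section{Unstable algebras}\label{s2}

The base field $k$ has characteristic zero and all schemes are quasi-projective. Smooth varieties may be disconnected. An \emph{affine bundle} is a torsor under a vector bundle. By Jouanolou's trick, every variety admits an affine bundle with affine total space.

\subsection{Cobordism and Gysin maps}

We use the localization sequence for $\Omega_*$, its invariance under affine bundles, and the identity $\Omega_*\otimes_{\laz}\zz=\CH_*$, all from \cite{LM}.

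\begin{lemma}\label{basic}
\begin{itemize}
\item[$(1)$] A graded $\laz$-submodule of $\Omega_*(Z)$ which maps onto $\CH_*(Z)$ is the whole of $\Omega_*(Z)$. In particular, $\Omega^*(X)=\laz\cdot 1+\laz\cdot\Omega^{>0}(X)$ for smooth connected $X$.
\item[$(2)$] If $T\to Z$ is projective and every point of $Z$ has a preimage with the same residue field, then $\Omega_*(T)\to\Omega_*(Z)$ is surjective.
\item[$(3)$] The pull-back along a composition of open embeddings and affine bundles is surjective. For a non-empty open $B\subset\aaa^M$, the map $\Omega_*(Z)\to\Omega_{*+M}(Z\times B)$ is bijective.
\end{itemize}
\end{lemma}

\begin{proof}
(1) is the graded Nakayama lemma. (2) holds for Chow groups, and so follows from (1). In (3), surjectivity is clear, and a rational point of $B$ gives a left inverse.
\end{proof}

We identify $\Omega_i(Z)$ with the Borel-Moore homology $\MGL^{BM}_{2i,i}(Z)$, see \cite{Le,Ho}. An l.c.i. morphism $g:Y'\to Y$ and a morphism $C\to Y$ give a refined Gysin map $g^!:\Omega_*(C)\to\Omega_*(C\times_YY')$. We take it to be the one defined by the fundamental classes of \cite{De,DJK}, and use the following standard properties.
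\begin{itemize}
\item[$(G1)$] The maps $g^!$ are compatible with composition, with projective push-forwards and with smooth pull-backs. If $g$ is smooth, then $g^!$ is the usual pull-back.
\item[$(G2)$] If $g_1$ is a Tor-independent base change of $g$ along $Y_1\to Y$, and $C$ maps to $Y_1$, then $g_1^!=g^!$ on $\Omega_*(C)$.
\item[$(G3)$] Let $\pi:H\to\operatorname{Spec}k$ be a scheme, $Y$ a smooth $H$-scheme of relative dimension $e$, and $C\subset Y$ a closed subset. Purity identifies $\Omega_{e-q}(C)$ with
$$\Hom_{SH(H)}\big(\Sigma^\infty Y/(Y-C),\ \Sigma^{2q,q}\pi^!\MGL\big).$$
For a morphism $g:Y'\to Y$ of smooth $H$-schemes, $g^!$ becomes composition with $g$.
\end{itemize}
The last assertion holds because the purity isomorphism is the product with the fundamental class of $Y\to H$, and fundamental classes are multiplicative under composition.

\subsection{A basis of operations}

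For a finite sequence $\vec n=(n_i)$ of positive integers put $\Omega^{\vec n}=\prod_i\Omega^{n_i}$. An \emph{operation} $\Omega^{\vec n}\to B^q$ is a natural transformation of set-valued functors on smooth varieties. So the term includes the internal poly-operations of \cite{Vi}.

Let $\proj$ be the category of the spaces $(\pp^\infty)^l$, with morphisms generated by permutations and by partial projections, diagonals, point embeddings and Segre embeddings. We identify morphisms which have the same effect on Picard groups. Then $\proj$ has finite products.

\begin{theorem}[{\cite[Theorems 5.1, 5.2]{Vi}}]\label{vishik}
Let $B^*$ be an oriented cohomology theory with localization, in the sense of \cite[Definition 2.1]{Vi}. Restriction to $\proj$ is a bijection from the operations $\Omega^{\vec n}\to B^q$ to the natural transformations $\Omega^{\vec n}\to B^q$ of functors on $\proj$.
\end{theorem}

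To obtain this form, note that $\Omega^{\vec n}$ is a retract of a power of $\Omega^*$, and subtract the value at zero. The theorem applies to $B^*(Y)=\Omega^*(X\times Y)$ for smooth $X$, see \cite[Example 2.11]{Vi}. It also applies to $B^*(Y)=\Omega^*(Y_K)$ for a field extension $K/k$, where localization follows from Lemma \ref{basic}(2) and resolution of singularities. Hence the operations $\Omega^{\vec n}\to\Omega^q$ and their compositions do not depend on $k$, and operations commute with extension of the base field.

The next statement combines Theorem \ref{vishik} with the computation of D.Ravenel and W.S.Wilson. Its topological part goes back to T.Kashiwabara \cite{Kash}.

\begin{proposition}\label{basis}
For every $\vec n$ there are operations $\Theta_j:\Omega^{\vec n}\to\Omega^{q_j}$, $j\geq0$, with $\Theta_0=1$, $q_j>0$ for $j>0$, and $q_j\to\infty$, which have the following properties.
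\begin{itemize}
\item[$(1)$] For smooth $X$, every operation $G:\Omega^{\vec n}\to\Omega^q(X\times-)$ equals $\sum_ja_j\times\Theta_j$ for unique $a_j\in\Omega^{q-q_j}(X)$. If $G(0)=0$, then $a_0=0$.
\item[$(2)$] An operation $G=\sum_j a_j\Theta_j:\Omega^{\vec n}\to\Omega^q$ vanishes on all varieties of dimension $\leq d$ if and only if $a_j=0$ whenever $q_j\leq d$.
\item[$(3)$] For every $d$ there are $l$ and $\alpha\in\Omega^{\vec n}((\pp^d)^l)$ such that any $G:\Omega^{\vec n}\to\Omega^q$ with $G(\alpha)=0$ vanishes on all varieties of dimension $\leq d$.
\end{itemize}
\end{proposition}

\begin{proof}
For a presheaf of sets $F$ on $\proj$, let $Q(F)$ be the graded $\laz$-module generated by symbols $\langle\alpha,b\rangle$, where $\alpha\in F((\pp^\infty)^l)$ and $b\in MU_*((\cc\pp^\infty)^l)$. The symbols are linear in $b$ and satisfy $\langle g^*\alpha,b\rangle=\langle\alpha,g_*b\rangle$ for morphisms $g$ of $\proj$. We have
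$$\Omega^*(X\times(\pp^\infty)^l)=\Omega^*(X)[[z_1,\ldots,z_l]]=\Hom_\laz\big(MU_*((\cc\pp^\infty)^l),\Omega^*(X)\big).$$
So transformations $F\to\Omega^*(X\times-)$ on $\proj$ are the same as $\laz$-linear maps $Q(F)\to\Omega^*(X)$. We write $\beta_I$ for the basis dual to the monomials $z^I$. Note that $Q(F\times F')=Q(F)\otimes_\laz Q(F')$, since this holds for representable presheaves and both sides preserve colimits in each variable.

Let $\underline{MU}_{2n}$ be the spaces of the $\Omega$-spectrum of $MU$. Since $\Omega^n=MU^{2n}$ on $\proj$, there is a natural map $Q(\Omega^n)\to MU_*(\underline{MU}_{2n})$. We claim that it is bijective.

As $\Omega^*$ is a presheaf of graded rings, the modules $Q(\Omega^n)$, $n\in\zz$, form a Hopf ring. It contains the elements $[a]=\langle a,1\rangle$ for homogeneous $a\in\laz$, and $b_i=\langle z,\beta_i\rangle$. By the continuity of transformations on $\proj$ \cite[Proposition 5.3]{Vi}, applied to the tautological transformation with coefficients in the square-zero extension $\laz\oplus Q(\Omega^n)$, the symbol $\langle\alpha,\beta_I\rangle$ depends only on finitely many terms of the series $\alpha$. A polynomial is built from constants and variables by sums and products, so the $[a]$ and the $b_i$ generate our Hopf ring. The point embedding gives $b_0=[0]$, and the Segre embedding gives the Ravenel-Wilson relation $b(s+_Ft)=b(s)+_{[F]}b(t)$ for the universal formal group law. By \cite{RW}, these generators and relations present the Hopf ring $MU_*(\underline{MU}_{2*})$. We get a surjection $MU_*(\underline{MU}_{2n})\to Q(\Omega^n)$ whose composite with the natural map is the identity. This proves the claim.

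Each $\underline{MU}_{2n_i}$ is connected, and its integral homology is torsion-free, even and of finite type \cite{Wi,RW}. Therefore
\begin{equation}\label{Q}
Q(\Omega^{\vec n})=MU_*\Big(\prod_i\underline{MU}_{2n_i}\Big)
\end{equation}
is $\laz$-free on elements $e_j$ of dimensions $2q_j\to\infty$, where $e_0$ is the class of a point and $q_j>0$ for $j>0$. Let $\Theta_j$ correspond to the dual basis under Theorem \ref{vishik}. The sum in (1) is finite on each variety, since $q_j\to\infty$. If $a_j$ is the value of $G$ on $e_j$, the sum agrees with $G$ on $\proj$, and hence everywhere. This gives (1).

The $e_j$ with $q_j\leq d$ span the same submodule as the symbols $\langle\alpha,[\pp^I]\rangle$, where $\pp^I\subset(\pp^\infty)^l$ is a product of projective subspaces of total dimension $\leq d$. The value of $G$ on such a symbol is the push-forward of $G(\alpha|_{\pp^I})$ to the point. This gives the ``only if'' part of (2), and the other part is clear.

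Only finitely many $\alpha$'s are needed to express these $e_j$. Their external sum restricts to each of them along a point embedding, since classes of positive degree vanish on a point. The restriction of this sum to $(\pp^d)^l$ satisfies (3).
\end{proof}

For $x\in\Omega^n(X)$ with $n>0$, let $I(x)\subset\Omega^*(X)$ be the ideal generated by the elements $G(x)$, for all operations $G:\Omega^n\to\Omega^q$ with $q>0$. It contains $x$, and it is generated by the finitely many non-zero $\Theta_j(x)$, $j>0$.

\subsection{The definition}

\begin{definition}\label{unst}
An \emph{unstable algebra} is a graded abelian group $R=\bigoplus_{q>0}R^q$ with a map $G_R:\prod_iR^{n_i}\to R^q$ for every operation $G:\Omega^{\vec n}\to\Omega^q$, $q>0$, such that:
\begin{itemize}
\item[$(i)$] the assignment $G\mapsto G_R$ respects projections, addition and composition;
\item[$(ii)$] for some $d$, every operation which vanishes on all varieties of dimension $\leq d$ acts as zero.
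\end{itemize}
Morphisms are graded maps commuting with all operations. We say that $R$ has \emph{finite type} if it is a finitely generated abelian group.
\end{definition}

The basic example is $\Omega^{>0}(X)$. Dropping the other degrees loses nothing, since for connected $X$ the $\laz$-module $\Omega^*(X)/\laz\cdot1$ has generators and relations in positive codimension \cite{LM,ViL}. Products are operations, and so is multiplication by an element of $\laz$, as long as the result has positive degree. So we can form the graded ring
$$\CH(R)=\zz\oplus R/\laz^{<0}R.$$
For smooth connected $X$ we have $\CH(\Omega^{>0}(X))=\CH^*(X)$.

\begin{lemma}\label{subq}
The unstable algebras of finite type are exactly the quotients of unstable subalgebras of the algebras $\Omega^{>0}((\pp^d)^l)$.
\end{lemma}

\begin{proof}
Such subquotients clearly have finite type. Conversely, let $x=(x_i)$ be homogeneous generators of the group $R$, of degrees $\vec n$. Take $d$ as in $(ii)$ and $\alpha$ as in Proposition \ref{basis}(3). The elements $G(\alpha)$ span an unstable subalgebra, and $G(\alpha)\mapsto G_R(x)$ is a well-defined surjective morphism from it to $R$.
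\end{proof}

\section{Finite cocycles}\label{s3}

In this section and the next one, $n>0$ is fixed.

\subsection{Cocycles and their Hilbert schemes}

Let $\Gr_m$ be the Grassmannian of $m$-planes in $k^{2m}$, with tautological bundle $\gamma_m$. The embedding $j:\Gr_m\to\Gr_{m+1}$, $L\mapsto L\oplus k\oplus0$, satisfies $j^*\gamma_{m+1}=\gamma_m\oplus\co$. A \emph{level} is a pair $(m,s)$ with $s+n\geq m$. To it we attach the bundle $\ce=\gamma_m\oplus\co^{s+n-m}$ of rank $s+n$ on $\Gr_m$. The same letter denotes its total space.

\begin{definition}
A \emph{cocycle} of level $(m,s)$ over a smooth variety $S$ is a triple $c=(W,U,\ffi)$. Here $W\subset S\times\aaa^s$ is a closed subscheme finite over $S$, $U$ is an \'etale neighborhood of $W$, and $\ffi:U\to\ce$ is a morphism such that $W$ is the scheme-theoretic preimage of the zero section. Triples which agree on a smaller neighborhood are identified.
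\end{definition}

By Voevodsky's lemma (see \cite[Section 2]{GN}), the set $\cf_{m,s}(S)$ of such cocycles is the set of maps of pointed Nisnevich sheaves $S_+\wedge(\pp^1)^{\wedge s}\to\Th(\ce)$. Pulling back the Thom class, we get a class $[c]\in\Omega^n(S)$. It is natural in $S$ and vanishes outside the image of $W$. If $\ffi$ is transversal to the zero section, then $[c]=[W\to S]$.

There are two commuting \emph{stabilizations}, which preserve the class. The one from $(m,s)$ to $(m,s+1)$ replaces $c$ by $(W\times0,U\times\aaa^1,\ffi\times id)$. The one from $(m,s)$ to $(m+1,s)$ composes $\ffi$ with the bundle map over $j$.

\begin{proposition}\label{GN}
If two cocycles over $S$ have the same class, then their stabilizations to a sufficiently high level $(m,s)$ define the same morphism $S\to\cf_{m,s}$ in the motivic homotopy category.
\end{proposition}

\begin{proof}
The spaces $E_s=\Th(\gamma_{s+n})$ form a model of $\Sigma^{2n,n}\MGL$. It is a Thom spectrum with bounding constant $1-n\leq0$ in the sense of \cite{GN}. For such a spectrum, \cite[Theorem 1.1]{GN} shows that
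$$\operatorname{colim}_s\underline{\Hom}\big((\pp^1)^{\wedge s},E_s\big)\longrightarrow\Omega^\infty E$$
is a motivic equivalence. The left side is the colimit of the $\cf_{m,s}$, and $S$ is a compact motivic space.
\end{proof}

Fix $r\geq1$. Let $H\subset\ov H$ be the Hilbert schemes of subschemes of length $r$ in $\aaa^s\subset\pp^s$, and let $\ca\to H$ be the universal subscheme. For a smooth variety $T$, let $T^\ca$ be the smooth $H$-scheme of pairs consisting of $\zeta\in H$ and a morphism $\zeta\to T$. Then $\ce^\ca$ is a vector bundle over $\Gr_m^\ca$, and we identify $\Gr_m^\ca$ with its zero section.

For a cocycle $c=(W,U,\ffi)$, let $W^{[r]}\subset S\times H$ be the relative Hilbert scheme of $W/S$. It is projective over $S$, so it is closed in $S\times\ov H$. Let $U^{[r]}$ be the scheme of triples consisting of $y\in S$, $\zeta\in H$ and a lifting of $y\times\zeta$ to $U$. It is an \'etale neighborhood of $W^{[r]}$ in $S\times\ov H$. Composition with $\ffi$ gives a morphism of smooth $\ov H$-schemes
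$$\ffi^{[r]}:U^{[r]}\to\ce^\ca,$$
and the preimage of the zero section is $W^{[r]}$.

\subsection{Finite morphisms generate}

The next lemma rests on \cite{KV}. The smoothing theorem of that paper was carried over to $\Omega^*$ by C.Huang \cite{Hu}.

\begin{lemma}\label{KV}
For smooth $X$, the group $\Omega^n(X)$ is generated by the classes of finite morphisms from smooth varieties.
\end{lemma}

\begin{proof}
By localization we may assume that $X$ is projective and connected. Consider the classes $g_*\big(c_1(L_1)\cdots c_1(L_h)\big)$, where $g:Y\to X$ is flat, $Y$ is smooth and projective, and the $L_i$ are line bundles. They span an $\laz$-submodule, since $Y$ can be multiplied by any smooth projective variety. By \cite[Theorem 1.6]{KV} they generate $\CH^*(X)$. So they generate $\Omega^*(X)$, by Lemma \ref{basic}(1).

Take such a class of degree $n$. Then $h$ exceeds the dimension of the fibers of $g$. Let $A$ be very ample on $Y$ and put $u(a)=g_*\prod_ic_1(L_i\otimes A^a)$. The coefficients of the formal multiple $[a](t)$ are polynomial functions of $a$ with values in the torsion-free ring $\laz$, and only finitely many of them contribute. Hence the finite differences of $u$ of high order vanish. It follows that $u(0)$ is an integral combination of values $u(a)$ with $a$ as large as we wish.

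For large $a$, each $L_i\otimes A^a$ is very ample, and vanishing on a subvariety of positive dimension imposes more than $\dim X$ conditions on its sections. So, given a closed $Y'\subset Y$, a general divisor of this bundle contains no positive-dimensional component of any fiber of $Y'\to X$. Cutting $Y$ successively by $h$ general divisors, we get a smooth variety which is finite over $X$ and represents $u(a)$.
\end{proof}

\subsection{Generic cocycles}

We need a uniform bound for the multiplicities of a generic map. The argument is J.-C.Tougeron's \cite{To}. Let $J_t$ be the affine space of $(e+n)$-tuples $g$ of polynomials in $y_1,\ldots,y_e$ of degree $\leq t$ without constant term. Let $\Sigma_t\subset J_t$ be the closed set where the ideal $(g)+(y)^{t+1}$ has colength $>t$. By Nakayama's lemma, a tuple of power series without constant term generates an ideal of colength $>t$ if and only if its $t$-jet lies in $\Sigma_t$.

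\begin{lemma}\label{toug}
The codimension of $\Sigma_t$ in $J_t$ tends to infinity with $t$.
\end{lemma}

\begin{proof}
We may work over $\ov k$. For $t'>t$, the set $\Sigma_{t'}$ lies in the preimage of $\Sigma_t$. Choose a point $g$ on each component of $\Sigma_t$, and add $y_i^{t+1}$ to $g_i$ for $i\leq e$. The leading forms of these $e$ polynomials have no non-trivial common zero, so the new tuple has finite colength. Hence, for large $t'$, the set $\Sigma_{t'}$ contains no component of the preimage of $\Sigma_t$, and its codimension is strictly larger.
\end{proof}

The following construction represents the negative of a class by a residual zero scheme, as is done in the theory of Euler class groups \cite{BS}.

\begin{proposition}\label{generic}
Let $X$ be a smooth affine equidimensional variety and $f:W_0\to X$ a finite morphism of codimension $n$ from a smooth variety. Then there are a non-empty affine open $B\subset\aaa^M$ and a cocycle $c=(W,U,\ffi)$ over $S=X\times B$ such that:
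\begin{itemize}
\item[$(1)$] $\ffi$ is transversal to the zero section, and $[c]=-[W_0\to X]$ in $\Omega^n(S)=\Omega^n(X)$;
\item[$(2)$] for every $r\geq1$, the morphism $\psi_r=(pr_X,\ffi^{[r]}):U^{[r]}\to X\times\ce^\ca$ induces a surjection
$$\psi_r^!:\Omega_*(X\times\Gr_m^\ca)\longrightarrow\Omega_*(W^{[r]}),$$
and this remains true after any extension of $k$.
\end{itemize}
\end{proposition}

\begin{proof}
Put $d=\dim X$. We use twice the cancellation theorem of H.Bass \cite{Ba}: on an affine scheme, stably isomorphic bundles of rank greater than the dimension are isomorphic.

\emph{Step 1: the ambient space.} As $W_0$ is affine, there is a bundle $\mathcal N$ on it, of some rank $m$, with $[\mathcal N]-m+n=[f^*T_X]-[T_{W_0}]$ in $K_0(W_0)$. After enlarging $m$, it is a direct summand of $\co^{2m}$. This gives a morphism from $W_0$ to the variety $\wt{\Gr}\subset\Gr_m\times\Gr_m$ of pairs of complementary planes. The first projection makes $\wt{\Gr}$ an affine bundle over $\Gr_m$. Choose also a closed embedding $W_0\subset\aaa^s$ with $s>\max(d,m)$. Put
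$$P=\aaa^s\times\wt{\Gr}\ \subset\ \ov P=\pp^s\times\Gr_m\times\Gr_m,\qquad e=\dim P=s+2m^2.$$
The complement $D=\ov P-P$ is a very ample divisor. The bundle $\cv=\ce\oplus T_{\Gr_m\times\Gr_m}$ on $\ov P$, with $\ce$ taken from the first Grassmannian, has rank $e+n$.

The variety $W_0$ is embedded in $X\times P$, and it is closed in $X\times\ov P$ because $f$ is finite. Its normal bundle has the same $K_0$-class as $\cv|_{W_0}$, so the two are isomorphic. An isomorphism is a section of $\cv$ over the first infinitesimal neighborhood $W_0'$ of $W_0$. By Nakayama's lemma, the zero scheme of any extension of this section coincides with $W_0$ near $W_0$.

\emph{Step 2: the linear system.} By Lemma \ref{toug}, choose $t$ such that $\Sigma_t$ has codimension $>d$. Choose $N\geq\max\big(2,\,d+1,\,dt,\,\binom{e+t}{e}\big)$. Let $\mathcal J$ be the ideal of $W_0'\sqcup(X\times D)$ in $X\times\ov P$. We trivialize $\co(D)$ over $P$. For large $a$ the following hold.
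\begin{itemize}
\item The bundle $\cv(aD)$ has a nowhere vanishing section $\tau$ on $\ov P$, as its rank exceeds $e$.
\item By Serre's vanishing theorem, $\cv(aD)$ has a section $\sigma_0$ on $X\times\ov P$ which restricts to $\tau$ on $X\times D$ and to the section of Step 1 on $W_0'$.
\item The sheaf $\mathcal J\cv((a-N)D)$ is generated by a finite-dimensional space $\Lambda_1$ of sections.
\end{itemize}
Put $\Lambda=\Lambda_1\cdot\Gamma(\ov P,\co(ND))\subset\Gamma(\mathcal J\cv(aD))$, and regard it as an affine space $\aaa^M$. Let $Y=(X\times P)-W_0$. Since $\co(ND)$ separates subschemes of length $\leq N$, we have:
\begin{itemize}
\item[$(*)$] for every subscheme $\zeta$ of length $\leq N$ in a geometric fiber of $Y\to X$, the sections from $\Lambda$ span $\Gamma(\zeta,\cv)$.
\end{itemize}

The zero scheme of the section $\sigma_0+\lambda$ on $X\times\Lambda\times\ov P$ does not meet $D$. So it is projective and affine over $X\times\Lambda$, that is, finite. It has the form $(W_0\times\Lambda)\sqcup W$. By $(*)$, $W$ is an affine bundle over $Y$ of the expected dimension. Thus the section is transversal to zero. The top Chern class of $\cv(aD)$ vanishes already on $\ov P$, by dimension. Pushing forward to $X\times\Lambda$, we obtain
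\begin{equation}\label{neg}
[W\to X\times\Lambda]=-[W_0\to X].
\end{equation}

\emph{Step 3: shrinking the parameter space.} Denote by $W_{y,\lambda}\subset P$ the geometric fibers of $W$ over $X\times\Lambda$. Property $(*)$ bounds the dimensions of three sets.
\begin{itemize}
\item The tuples $(y,\lambda,p_0,\ldots,p_d)$, with distinct $p_i\in W_{y,\lambda}$, form a set of dimension at most $d+M-(d+1)n$.
\item The triples $(y,\lambda,p)$, such that $W_{y,\lambda}$ has length $>t$ at $p$, form a set of dimension at most $d+M-n-(d+1)$. Indeed, for fixed $(y,p)$ the $t$-jet of $\sigma_0+\lambda$ is a surjective affine function of $\lambda$. It has to vanish at $p$ and lie in $\Sigma_t$.
\item The triples $(y,\lambda,\zeta)$, where $\zeta\subset W_{y,\lambda}$ has length $2$ and lies in a fiber of $P\to\aaa^s$, form a set of dimension at most $d+M+(2e-s)-2(e+n)$.
\end{itemize}
All three numbers are less than $M$. Let $B\subset\Lambda$ be a non-empty affine open subset avoiding the images of these sets, and restrict $W$ to $S=X\times B$. Now the fibers of $W\to S$ have length $\leq dt\leq N$. The finite morphism $W\to S\times\aaa^s$ has fibers of length $\leq1$, so it is a closed embedding.

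The normal bundle of $W$ in $S\times P$ is $\cv|_W$. Hence its normal bundle in $S\times\aaa^s$ is stably isomorphic to $\ce|_W$. The generic fiber of $W\to B$ is affine of dimension less than $s+n$, so the two bundles are isomorphic on it. After shrinking $B$, they are isomorphic on $W$.

Since $W$ is smooth and affine, it has an affine \'etale neighborhood $U$ in $S\times\aaa^s$ which retracts onto it. Pull $\ce$ back along $U\to W\to\Gr_m$. Our isomorphism is a section of this bundle over the first infinitesimal neighborhood of $W$. Extend it to $U$, and shrink $U$ until its zero scheme is $W$. We get a transversal cocycle $c=(W,U,\ffi)$, and (1) follows from (\ref{neg}).

\emph{Step 4: Hilbert schemes.} For $r>N$ the scheme $W^{[r]}$ is empty. Let $r\leq N$. By $(*)$, $W^{[r]}$ is open in an affine bundle of rank $M-r(e+n)$ over the relative Hilbert scheme of $Y/X$. The latter is open in $X\times\operatorname{Hilb}^r(P)$. By Step 3, the image of $W^{[r]}$ lies in the open part $X\times\wt{\Gr}^\ca$, formed by the subschemes which embed into $\aaa^s$. Finally, $\wt{\Gr}^\ca$ is an affine bundle of rank $rm^2$ over $\Gr_m^\ca$. So
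\begin{equation}\label{sm}
W^{[r]}\longrightarrow X\times\Gr_m^\ca
\end{equation}
is a composition of open embeddings and affine bundles, of relative dimension $M-r(s+n+m^2)$.

The map (\ref{sm}) is the restriction of $\psi_r$ over the zero section. The source and the target of $\psi_r$ are smooth over $H$, of relative dimensions $d+M$ and $d+r(s+n+m^2)$. Thus the fibers of $\psi_r$ over the zero section are smooth of the expected dimension, and $\psi_r$ is smooth along $W^{[r]}$. By $(G1)$, $\psi_r^!$ is the pull-back along (\ref{sm}). It is surjective by Lemma \ref{basic}(3), over $k$ and over any extension.
\end{proof}

\begin{corollary}\label{rep}
On a smooth affine variety $X$, every element of $\Omega^n(X)$ is the class of a finite morphism from a smooth variety, and also the class of a cocycle.
\end{corollary}

\begin{proof}
We may assume $X$ connected. In Proposition \ref{generic}, the fiber of $W$ over a general rational point $b\in B$ is smooth, finite over $X$, and has class $-[W_0]$. So the classes of finite morphisms form a group, which is $\Omega^n(X)$ by Lemma \ref{KV}. The restriction of $c$ to $X\times b$ is a cocycle with class $-[W_0]$.
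\end{proof}

\section{Multiple point operations}\label{s4}

Fix a smooth equidimensional variety $X$, a level $(m,s)$, a length $r\geq1$ and a homogeneous class $\xi\in\Omega_*(X\times\Gr_m^\ca)$. For a cocycle $c$ of this level over any smooth $S$, we have the class $(id_X\times\ffi^{[r]})^!\xi\in\Omega_*(X\times W^{[r]})$. Denote by
$$G_\xi(c)\in\Omega^q(X\times S)$$
its push-forward. Here $q$ is the relative dimension of $X\times\ce^\ca$ over $H$ minus the dimension of $\xi$. One may think of $\xi$ as a condition on the fibers of $W\to S$ which depends on a point of $X$.

\begin{lemma}\label{htpy}
The class $G_\xi(c)$ is natural in $S$ and depends only on the motivic homotopy class of $c:S\to\cf_{m,s}$.
\end{lemma}

\begin{proof}
Let $\pi:\ov H\to\operatorname{Spec}k$ be the projection. Consider the Nisnevich sheaf $\Th(\ce^\ca)=\ce^\ca/(\ce^\ca-\Gr_m^\ca)$ on smooth $\ov H$-schemes. The map $\ffi^{[r]}$ on $U^{[r]}$ and the base point on the complement of $W^{[r]}$ glue to a section of this sheaf over $S\times\ov H$. The section does not change when $U$ is shrunk, and it commutes with base change in $S$. So we get a morphism of presheaves of pointed sets
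$$\cf_{m,s}\longrightarrow\pi_*\Th(\ce^\ca).$$
By $(G3)$, $\xi$ is a morphism $\Sigma^\infty X_+\wedge\Th(\ce^\ca)\to\Sigma^{2q,q}\pi^!\MGL$ in $SH(\ov H)$. Using adjunction, and then the counit for the projective map $\pi$, we obtain a morphism in $SH(k)$:
$$\Sigma^\infty X_+\wedge\cf_{m,s}\longrightarrow\Sigma^{2q,q}\pi_*\pi^!\MGL\longrightarrow\Sigma^{2q,q}\MGL.$$
By $(G3)$ again, the first arrow sends $c$ to the image of $(id\times\ffi^{[r]})^!\xi$ in $\Omega_*(X\times S\times\ov H)$. The second arrow is the push-forward to $X\times S$. Thus $G_\xi(c)$ is the pull-back along $c$ of a fixed cohomology class of $X_+\wedge\cf_{m,s}$.
\end{proof}

\begin{lemma}\label{stab}
For each of the two stabilizations $c\mapsto c'$ there is a class $\xi'$ at the new level such that $G_{\xi'}(c')=G_\xi(c)$ for all $c$.
\end{lemma}

\begin{proof}
We omit the factor $X$ from the notation. In both cases $W^{[r]}$ is unchanged as an $S$-scheme, and we find $\xi'$ with $(\ffi'^{[r]})^!\xi'=(\ffi^{[r]})^!\xi$.

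\emph{From $(m,s)$ to $(m+1,s)$.} Let $O\subset\Gr_{m+1}$ be the open set of planes which project injectively to $k^{2m}\oplus k$, with image not contained in $k^{2m}$. Intersecting the image with $k^{2m}$ defines $\rho:O\to\Gr_m$ with $\rho j=id$. Let $\xi'$ be any extension of $(\rho^\ca)^!\xi$ from the open subset $O^\ca$ to $\Gr_{m+1}^\ca$. Then $(j^\ca)^!\xi'=\xi$ by $(G1)$. The map $\ffi'^{[r]}$ is the composition of $\ffi^{[r]}$ with the base change of $j^\ca$ along the vector bundle $\ce'^\ca\to\Gr_{m+1}^\ca$. The claim follows from $(G1)$ and $(G2)$.

\emph{From $(m,s)$ to $(m,s+1)$.} The subschemes of $\aaa^{s+1}$ which embed into $\aaa^s$ form an open subset $H'$ of the new Hilbert scheme. It is the vector bundle $(\aaa^1)^\ca$ over $H$, and the scheme $W^{[r]}$ of $c'$ lies over its zero section. So we may restrict everything to $H'$. There the new Grassmannian is $\Gr_m^\ca\times_HH'$, and
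$$\ffi'^{[r]}=\ffi^{[r]}\times\Delta:\ U^{[r]}\times_HH'\longrightarrow(\ce^\ca\times_HH')\times_HH'.$$
On the right, the first copy of $H'$ comes from the new trivial summand of the bundle, and the second is the base. Let $u$ be the projection forgetting the second copy. Place $\xi$ on the zero section of $\ce^\ca\times_HH'$. Then $u^!\xi$ is a class on $\Gr_m^\ca\times_HH'$, and we take for $\xi'$ any extension of it. Since $u\circ\ffi'^{[r]}=\ffi^{[r]}\times id$ is a smooth base change of $\ffi^{[r]}$, the claim follows again from $(G1)$ and $(G2)$.
\end{proof}

\begin{proposition}\label{mult}
There are elements $a_j\in\Omega^*(X)$, depending only on $\xi$, such that for every cocycle $c$ of level $(m,s)$ over a smooth affine variety
$$G_\xi(c)=\sum_{j>0}a_j\times\Theta_j([c]).$$
\end{proposition}

\begin{proof}
Choose a cofinal chain of stabilizations starting at $(m,s)$, and transport $\xi$ along it by Lemma \ref{stab}. Let $S$ be smooth and affine. By Corollary \ref{rep}, any $x\in\Omega^n(S)$ is the class of a cocycle $c'$ of some level in the chain. Put $G(x)=G_{\xi'}(c')$, where $\xi'$ is the transported class. By Proposition \ref{GN} and Lemmas \ref{htpy} and \ref{stab}, this is independent of $c'$ and natural in $S$. The empty cocycle shows that $G(0)=0$.

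Both $\Omega^n$ and $\Omega^q(X\times-)$ are invariant under affine bundles. So, by Jouanolou's trick, $G$ extends to an operation on all smooth varieties. It remains to apply Proposition \ref{basis}(1).
\end{proof}

\section{Main results}\label{s5}

\begin{theorem}\label{MAIN}
Let $R$ be an unstable algebra of finite type. Then there is a smooth affine rational variety $X$ over $\qq$ with an isomorphism of unstable algebras
$$\Omega^{>0}(X)\cong R,$$
such that $\Omega^{>0}(X)\to\Omega^{>0}(X_K)$ is bijective for every field $K$ of characteristic zero.
\end{theorem}

It will be deduced from the following statement.

\begin{theorem}\label{supp}
Let $X$ be a smooth connected affine variety over $k$, and let $x_1,\ldots,x_h$ be homogeneous elements of $\Omega^{>0}(X)$. Then there are a non-empty affine open $B\subset\aaa^M$ and a nowhere dense closed subset $Z\subset X\times B$ with the following properties.
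\begin{itemize}
\item[$(1)$] For every extension $K/k$, the image of $\Omega_*(Z_K)$ in $\Omega^*((X\times B)_K)=\Omega^*(X_K)$ is the ideal $\sum_iI((x_i)_K)$. Equivalently,
$$\Omega^*\big((X\times B-Z)_K\big)=\Omega^*(X_K)\Big/\sum_iI((x_i)_K).$$
\item[$(2)$] There are finitely many homogeneous elements of $\Omega_*(Z)$ which generate the $\Omega^*(X_K)$-module $\Omega_*(Z_K)$ for every $K/k$.
\end{itemize}
\end{theorem}

\subsection{Generic supports}

\begin{proof}[Proof of Theorem \ref{supp}]
Suppose $(B_i,Z_i)$ works for $x_i$. Take $B=\prod_iB_i$, and let $Z$ be the union of the preimages of the $Z_i$. This pair works for the whole collection, by Lemma \ref{basic}(2),(3). So we may consider a single class $x\in\Omega^n(X)$.

Represent $-x$ by a finite morphism (Corollary \ref{rep}), and let $c=(W,U,\ffi)$ be the cocycle over $S=X\times B$ given by Proposition \ref{generic}. Then $[c]=x$. Let $Z\subset S$ be the image of $W$. It has codimension $\geq n$. The conclusions of Proposition \ref{generic} are preserved by extension of the base field, so the arguments below apply to any $K$, and we omit it from the notation.

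(1) The class $x$ vanishes on $S-Z$, and hence so does $\Theta_j(x)$ for $j>0$. By localization, $I(x)$ is contained in the image of $\Omega_*(Z)$.

Conversely, let $z\in Z$, and let $r$ be the length of the fiber $W_z$. This fiber is itself a point of $W^{[r]}$ with residue field $k(z)$. So Lemma \ref{basic}(2) applies to the projective morphism $pr:\coprod_{r\geq1}W^{[r]}\to Z$. By Proposition \ref{generic}(2), the group $\Omega_*(Z)$ is therefore generated by the classes
\begin{equation}\label{gens}
pr_*\psi_r^!\xi,\qquad \xi\in\Omega_*(X\times\Gr_m^\ca),\quad r\geq1.
\end{equation}
Let $\delta:S\to X\times S$ be the graph of the projection. The map $\psi_r$ is the composition of the graph $U^{[r]}\to X\times U^{[r]}$ with $id\times\ffi^{[r]}$, and this graph is a Tor-independent base change of $\delta$. By $(G1)$, $(G2)$ and Proposition \ref{mult}, the image of (\ref{gens}) in $\Omega^*(S)$ is
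$$\delta^*G_\xi(c)=\sum_{j>0}a_j\cdot\Theta_j(x)\ \in\ I(x).$$

(2) The map $\Omega_*(Z)\to\Omega^*(S)$ may have a kernel, so we pass to a variety in which $Z$ is doubled. Its equation is that of the quadrics of \cite{ADF}. Let $g_1,\ldots,g_b$ generate the ideal of $Z$, and put
$$T=\Big\{u(1-u)=\sum_ig_iv_i\Big\}\subset S\times\aaa^{1+b}.$$
The projection $p:T\to S$ is smooth. We have $p^{-1}(Z)=Z_0\sqcup Z_1$, where $Z_\epsilon=Z\times\aaa^b$ is given by $u=\epsilon$. Let
$$\iota:\Omega_*(Z)\cong\Omega_{*+b}(Z_0)\longrightarrow\Omega^*(T)$$
be the push-forward. It is $\Omega^*(X)$-linear, and we claim that it is injective. The smooth map $T-Z_0\to S$ is a composition of affine bundles over $Z$, and also over $S-Z$. By the long localization sequences and the five lemma, it induces an isomorphism on $\MGL^{*,*}$. So the restriction from $T$ to $T-Z_0$ is surjective in all bidegrees, and the claim follows.

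The cocycle $p^*c$ is the disjoint union of two cocycles $c_0$ and $c_1$, lying over $Z_0$ and $Z_1$. Put $x_0=[c_0]$, and let $\delta_T:T\to X\times T$ be the graph of the projection. Gysin maps commute with smooth pull-backs, so the computation of part (1) gives
$$\iota(pr_*\psi_r^!\xi)=\delta_T^*G_\xi(c_0)=\sum_{j>0}a_j\cdot\Theta_j(x_0).$$
Each $\Theta_j(x_0)$ with $j>0$ vanishes outside $Z_0$, so it equals $\iota(\zeta_j)$ for a unique $\zeta_j\in\Omega_*(Z)$. Only finitely many $\zeta_j$ are non-zero. By the injectivity of $\iota$, they generate $\Omega_*(Z)$ over $\Omega^*(X)$. As operations commute with field extensions, the elements $\zeta_j$ obtained over $K$ are the images of those obtained over $k$.
\end{proof}

\subsection{Quotients and ideals}

From now on $k=\qq$. A variety $X$ with the properties listed in Theorem \ref{MAIN} will be called a \emph{model} of $R$.

\begin{proposition}\label{quot}
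Let $V$ be a smooth affine rational variety such that $\Omega^{>0}(V)$ has finite type and maps onto $\Omega^{>0}(V_K)$ for every $K$. Let $\theta:\Omega^{>0}(V)\to R$ be a surjective morphism of unstable algebras which factors through every $\Omega^{>0}(V_K)$. Then $R$ has a model. In particular, if an algebra of finite type has a model, then so do its quotients.
\end{proposition}

\begin{proof}
Let $x_1,\ldots,x_h$ be homogeneous generators of the group $J=\ker\theta$. By Lemma \ref{basic}(1), the positive part of $\sum_iI((x_i)_K)$ is spanned by the images of the elements $a\,\Theta_j(x_i)$ and $a\,y\,\Theta_j(x_i)$ of positive degree, with $j>0$, $a\in\laz$ and $y\in\Omega^{>0}(V)$. These elements are values of operations which vanish when $x_i=0$, so they lie in $J$. Thus this positive part is the image of $J$.

By Theorem \ref{supp}(1), the rational variety $V'=V\times B-Z$ has $\Omega^{>0}(V'_K)=R$ for every $K$, compatibly with base change. An affine variety which is an affine bundle over $V'$ is a model of $R$.
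\end{proof}

\begin{proposition}\label{ideal}
Let $X$ be a model of an algebra $R$ of finite type, and let $x_1,\ldots,x_h\in R$ be homogeneous. Then the positive part $I$ of the ideal $\sum_iI(x_i)\subset\Omega^*(X)$ is an unstable subalgebra of $R$ which has a model.
\end{proposition}

\begin{proof}
Let $Z\subset S=X\times B$ be given by Theorem \ref{supp}. We may replace $S$ by a vector bundle over it and $Z$ by its preimage. Taking the normal bundle of an embedding into an affine space, we make $T_S$ trivial.

Then $S$ has trivial conormal bundle in some affine space. Lift a basis of this bundle to polynomials. The variety $S$ is open and closed in their zero scheme, and we remove the other components by inverting a function, which takes one more coordinate and one more equation. Next, add coordinates $g_1,\ldots,g_b$, together with equations setting them equal to generators of the ideal of $Z$. We arrive at a presentation
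$$S=\{F_1=\ldots=F_c=0\}\subset\aaa^e,\qquad Z=S\cap\{g_1=\ldots=g_b=0\},$$
in which the $dF_i$ are independent along $S$ and the $g_\mu$ are among the coordinates of $\aaa^e$. Define
$$V=\Big\{F_i=\sum_{\mu,\nu}w_{i\mu\nu}\,g_\mu g_\nu,\quad i=1,\ldots,c\Big\}\subset\aaa^e\times\aaa^{cb^2}.$$

The closed subset $Z'=V\cap\{g=0\}$ is $Z\times\aaa^{cb^2}$. Along $Z'$ the differentials of the equations are the $dF_i$. The complement $V-Z'$ is an affine bundle over the open subset $\{g\neq0\}$ of $\aaa^e$. So $V$ is smooth of pure dimension $\dim S+cb^2$, which exceeds $\dim Z'$. It follows that $V$ is irreducible and rational.

We have $\Omega^{>0}((V-Z')_K)=0$. Hence every element of $\Omega^{>0}(V_K)$ comes from $\Omega_*(Z'_K)\cong\Omega_*(Z_K)$. By Theorem \ref{supp}(2) and the assumption on $X$, the latter is generated over $\laz$ by finitely many elements defined over $\qq$. Therefore $\Omega^{>0}(V)$ has finite type and maps onto every $\Omega^{>0}(V_K)$.

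The variety $S$ is the fiber of $V\to\aaa^{cb^2}$ over $w=0$, and it has the expected dimension. By $(G1)$ and $(G2)$, restriction to $S$ takes the push-forward of $\zeta\times\aaa^{cb^2}$ to the push-forward of $\zeta$, for any $\zeta\in\Omega_*(Z)$. So, by Theorem \ref{supp}(1), the morphism of unstable algebras
$$\theta:\Omega^{>0}(V)\longrightarrow\Omega^{>0}(S)=R$$
has image $I$. It factors through $\Omega^{>0}(V_K)$, because $\Omega^{>0}(S_K)=R$. Now Proposition \ref{quot} applies.
\end{proof}

\subsection{Subalgebras}

\begin{proof}[Proof of Theorem \ref{MAIN}]
By Lemma \ref{subq}, $R$ is a quotient of an unstable subalgebra $C$ of $A=\Omega^{>0}((\pp^d)^l)$. By Proposition \ref{quot}, it suffices to find a model of $C$. Let $x_1,\ldots,x_h$ be homogeneous generators of the group $C$.

We construct subalgebras $A=A_0\supset A_1\supset\ldots$, each of which contains $C$ and has a model. A model of $A_0$ is given by Jouanolou's trick. Given a model of $A_i$, let $A_{i+1}$ be the subalgebra which Proposition \ref{ideal} attaches to $x_1,\ldots,x_h$.

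The elements $\Theta_j(x_\mu)$, $j>0$, lie in $C$. So Lemma \ref{basic}(1) shows that $A_{i+1}$ is contained in the positive part of $C+\laz\cdot C\cdot A_i$. Since products and multiplications by $\laz$ are operations, they may be computed in $\Omega^*((\pp^d)^l)$. By induction, $A_i$ is contained in the positive part of
$$C+\laz\cdot\underbrace{C\cdots C}_{i}\cdot A.$$
A product of more than $dl$ classes of positive degree on $(\pp^d)^l$ is zero. Hence $A_{dl}=C$, and $C$ has a model.
\end{proof}

\section{Chow rings and other applications}\label{s6}

\begin{theorem}\label{chow}
For a graded ring $C^*$ which is finitely generated as an abelian group, the following are equivalent:
\begin{itemize}
\item[$(a)$] $C^*$ is the Chow ring of a smooth connected variety over some field of characteristic zero;
\item[$(b)$] $C^*\cong\CH(R)$ for an unstable algebra $R$ of finite type;
\item[$(c)$] there is a smooth affine rational variety $X$ over $\qq$ with $\CH^*(X_K)\cong C^*$ for every field $K$ of characteristic zero.
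\end{itemize}
\end{theorem}

\begin{proof}
If $C^*=\CH^*(Y)$, then $\Omega^*(Y)$ is a finitely generated $\laz$-module by Lemma \ref{basic}(1). So $\Omega^{>0}(Y)$ has finite type, and $(a)$ implies $(b)$. Theorem \ref{MAIN} shows that $(b)$ implies $(c)$, and $(c)$ trivially implies $(a)$.
\end{proof}

By Theorem \ref{vishik} and Lemma \ref{subq}, condition $(b)$ involves only power series over the Lazard ring. The equivalence of $(a)$ and $(c)$ shows that the arithmetic of the base field produces no additional finitely generated Chow rings: all of them already occur for rational affine varieties over $\cc$.

Topology supplies many unstable algebras.

\begin{corollary}
For every finite connected CW complex $T$ there is a smooth affine rational variety $X$ over $\qq$ with $\Omega^q(X)\cong MU^{2q}(T)$ for all $q>0$, compatibly with all operations. If $H^*(T,\zz)$ is torsion-free, then $\CH^*(X)\cong H^{2*}(T,\zz)$ as graded rings.
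\end{corollary}

\begin{proof}
By (\ref{Q}), the operations $\Omega^{\vec n}\to\Omega^q$ are the elements of $MU^{2q}(\prod_i\underline{MU}_{2n_i})$. Compositions agree, because on both sides they are determined on $\proj$. So the operations act on the finitely generated group $R=\bigoplus_{q>0}MU^{2q}(T)$.

The space $\prod_i\underline{MU}_{2n_i}$ is simply connected with torsion-free even homology, so it has a cell structure with even cells only. By Proposition \ref{basis}(2), an operation vanishing on varieties of dimension $\leq d$ restricts to zero on its $2d$-skeleton. Hence such an operation acts as zero on $R$ if $\dim T\leq2d$. Thus $R$ is an unstable algebra of finite type, and Theorem \ref{MAIN} applies. In the torsion-free case the Atiyah-Hirzebruch spectral sequence degenerates, so $\CH(R)=H^{2*}(T,\zz)$.
\end{proof}

Finally, Theorem \ref{supp} gives a Nullstellensatz for operations: every implication between identities which holds on all varieties is explained by the operations themselves.

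\begin{corollary}
Let $G,G_1,\ldots,G_h$ be operations on $\Omega^{\vec n}$ with values in positive degrees. Suppose that, on all smooth varieties over $k$, the equalities $G_1(x)=\ldots=G_h(x)=0$ imply $G(x)=0$. Then $G(x)\in\sum_iI(G_i(x))$ for every smooth $X$ over $k$ and every $x\in\Omega^{\vec n}(X)$.
\end{corollary}

\begin{proof}
We may assume that $X$ is connected and affine. Apply Theorem \ref{supp} to the classes $G_i(x)$. They vanish on $X\times B-Z$, so $G(x)$ vanishes there as well. The kernel of the restriction to this variety is $\sum_iI(G_i(x))$.
\end{proof}

\end{document}
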